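\documentclass[12pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\dd}{\mathfrak d}
\newcommand{\dbar}{\bar\partial}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\rI}{\mathrm I}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}

\title{Complete hyperk\"ahler four-manifolds containing a curve of positive genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a complete hyperk\"ahler four-manifold containing a compact holomorphic curve of positive genus is elliptically fibered and has square integrable curvature.
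No assumption is made on the curvature, the volume growth, or the topology.
As an application we show that such a manifold, if it is neither compact nor flat, is a gravitational instanton of type ALG, ALG$^*$, ALH, or ALH$^*$.
\end{abstract}

\section{Introduction}

Complete non-compact hyperk\"ahler four-manifolds were first studied in physics, and many of the known examples go back to Tian and Yau~\cite{TY} and to Hein~\cite{Hein}.
We begin by recalling the class for which a classification is available.

\begin{definition}
A \emph{hyperk\"ahler four-manifold} is a connected Riemannian four-manifold $(X,g)$ with holonomy contained in $\mathrm{SU}(2)$.
It is a \emph{gravitational instanton} if it is complete, non-compact, non-flat, and its \emph{energy} $\int_X|\Rm|^2$ is finite.
\end{definition}

A hyperk\"ahler metric is Ricci-flat and is K\"ahler for a two-sphere of complex structures.
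If it is complete and $X$ is non-compact, then $X$ has one end unless it is a flat cylinder $\R\times T^3$.
We leave the cylinder aside.

Sun and Zhang~\cite[Thm.\,1.2]{SZ} proved that every gravitational instanton is of type ALE, ALF, ALG, ALG$^*$, ALH, or ALH$^*$.
The last four types are closely tied to rational elliptic surfaces~\cite{Hein,CC,CV,HSVZ}.
All these classification results assume finite energy or an asymptotic condition, and such an assumption cannot simply be dropped, since there are complete examples of infinite topological type~\cite{AKL}.
To understand complete hyperk\"ahler four-manifolds without it is an open problem, see the last section of~\cite{SZ}.
To the best of our knowledge the following was open even for elliptic surfaces.
Can an elliptic surface with infinitely many singular fibers carry a complete hyperk\"ahler metric?
Can the complement of a fiber in a rational elliptic surface, or the product of $\C$ with an elliptic curve, carry a complete Ricci-flat K\"ahler metric of infinite energy?

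We answer these questions in the negative.
In fact the fibration need not be given in advance, because a single curve produces it.

\begin{thm}\label{Thm_Main}
Let $(X,g)$ be a complete hyperk\"ahler four-manifold with one end.
Assume that for one of its complex structures $X$ contains a compact connected holomorphic curve $Z$, whose intersection matrix is not negative definite.
Then the following holds.
\begin{enumerate}
\item There is a proper holomorphic function $z\colon X\to\C$ with connected fibers. The general fiber is an elliptic curve and $Z$ is the support of a fiber.
\item $X$ is biholomorphic either to $\C\times E$, where $E$ is an elliptic curve, or to $Y\setminus F$, where $Y$ is a rational elliptic surface with a section and $F$ is a fiber.
\item The special K\"ahler structure induced on the base has at infinity one of the conical or logarithmic singularities listed in Table~\ref{Table}.
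\item The energy is finite and equals
\[
\int_X|\Rm|^2=8\pi^2\chi(X)\le 96\pi^2 .
\]
\end{enumerate}
\end{thm}

By the adjunction formula, every irreducible compact curve of positive arithmetic genus satisfies the hypothesis.
The theorem has the following consequences.

\begin{corollary}\label{Cor_Classification}
A manifold as in Theorem~\ref{Thm_Main} is either flat or a gravitational instanton of type ALG, ALG$^*$, ALH, or ALH$^*$.
In particular, every complete Ricci-flat K\"ahler metric on $Y\setminus F$ is such a gravitational instanton.
Moreover, every complete Ricci-flat K\"ahler metric on $\C\times E$ is flat.
\end{corollary}

\begin{corollary}\label{Cor_SLag}
Let $X$ be a complete hyperk\"ahler four-manifold with one end.
\begin{itemize}
\item The image of any compact connected immersed special Lagrangian surface of positive genus is a smooth fiber of a special Lagrangian torus fibration $X\to\R^2$.
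\item If $X$ has infinite energy, then every compact connected holomorphic curve in $X$ is an ADE configuration of $(-2)$-spheres.
\end{itemize}
\end{corollary}

Collins, Jacob, and Lin~\cite{CJL} obtained a fibration from one special Lagrangian torus under hypotheses on the curvature, the injectivity radius, and the topology.
The first part of Corollary~\ref{Cor_SLag} removes these hypotheses.
The examples of~\cite{AKL} show that arbitrarily long chains of spheres do occur in the second part.

For statement 3 of Theorem~\ref{Thm_Main} we use a result of Callies and Haydys~\cite{CH}, which builds on~\cite{Hay}: the order of a special K\"ahler \emph{metric} at an isolated singularity determines the local model of the flat \emph{connection}.
At the puncture $z=\infty$, nothing is known a priori and singular fibers might accumulate.
The completeness of $g$ yields the gradient bound $|dz|\le C(1+|z|)$, which says that the special K\"ahler metric is at least as large as a cylinder.
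This one-sided bound rules out essential singularities and leaves only finitely many models.
A different criterion excluding essential singularities, an upper bound on the area, was recently found in~\cite{SWX}.
The same gradient bound then controls the boundary term in the Chern--Gauss--Bonnet formula.

Several other ingredients are borrowed.
The expression for the metric on the base in terms of the discriminant is due to~\cite{GSVY}.
Solving the Poincar\'e--Lelong equation through its trace goes back to~\cite{MSY}, and our solution of the Poisson equation is modeled on~\cite{LT}.
The covering argument in Lemma~\ref{Lem_Proper} is of the kind used in~\cite{SS}, and the use of pluriharmonic functions to fiber a complete K\"ahler manifold follows~\cite{NR}.
Identity~\eqref{Eq_CS} is an instance of the double transgression of Bott and Chern~\cite{BC}.

The special K\"ahler geometry is treated in Section~\ref{Sect_Models}, and the statements above are proved in Section~\ref{Sect_Proofs}.

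\section{Preliminaries}\label{Sect_Prelim}

In this section we collect the notation and the known results that we use.

\paragraph{Conventions.}
We write $\omega$ for the K\"ahler form and $\Omega$ for the parallel holomorphic two-form, scaled to take the value $1$ on special unitary frames.
We set $dd^c=\frac i\pi\partial\dbar$.
The norm of the curvature is normalized so that the Euler form of $g$ is $\frac1{8\pi^2}|\Rm|^2\,d\mathrm{vol}$.
We fix $p\in X$ and put $r=d(p,\cdot)$, $B_s=B(p,s)$, and $\Vol(s)=\Vol B_s$.
The letters $c$ and $C$ denote positive constants, and $f_1\asymp f_2$ means $cf_1\le f_2\le Cf_1$.

\medskip

A complete non-compact four-manifold with non-negative Ricci curvature has the following properties, see~\cite{Li}.
\begin{itemize}
\item[(R1)] The ratio $\Vol B(x,s)/s^4$ is non-increasing in $s$, and $\Vol(s)\ge cs$ for $s\ge1$.
\item[(R2)] A positive harmonic function on $B(x,2s)$ satisfies $\sup u\le C\inf u$ on $B(x,s)$ with a universal $C$. Bounded harmonic functions on the whole manifold are constant.
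\item[(R3)] If $u$ is harmonic on $B(x,s)$, then $|\nabla u|^2(x)\Vol B(x,s)\le C\int_{B(x,s)}|\nabla u|^2$ with a universal $C$.
\item[(R4)] There are at most two ends.
\end{itemize}

Next, let $z\colon X\to\C$ be a proper holomorphic function with connected fibers $F_z$ on a holomorphic symplectic surface $(X,\Omega)$.
The smooth fibers are elliptic curves, and each of them carries the holomorphic one-form $\vartheta=\Omega/dz$.
Let $\varpi_1,\varpi_2$ be the periods of $\vartheta$, ordered so that $\tau=\varpi_2/\varpi_1$ has positive imaginary part.
The primitives of $\varpi_1dz$ and $\varpi_2dz$ are conjugate special coordinates of a special K\"ahler structure on the set of regular values~\cite[Sect.\,3]{Freed}.
Its flat connection has integral holonomy.
Its metric $w|dz|^2$ and its cubic form are given by
\begin{equation}\label{Eq_SK}
w=\im\tau\,|\varpi_1|^2=\frac i2\int_{F_z}\vartheta\wedge\bar\vartheta,
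\qquad
\Xi=\frac14\,\frac{d\tau}{dz}\,\varpi_1^2\,dz^3 .
\end{equation}

\begin{thm}[{\cite[Thm.\,1.1]{Hay}, \cite[Sect.\,1]{CH}}]\label{Thm_CH}
Consider a special K\"ahler structure on a punctured disc with coordinate $\zeta$, whose cubic form has finite order at the origin.
Then its metric is either
\[
|\zeta|^\beta\bigl(C+o(1)\bigr)|d\zeta|^2\quad\text{with }\beta\in\R,
\qquad\text{or}\qquad
-|\zeta|^\beta\log|\zeta|\,\bigl(C+o(1)\bigr)|d\zeta|^2\quad\text{with }\beta\in\Z .
\]
In both cases the holonomy of the flat connection around the origin has trace $2\cos\pi\beta$.
\end{thm}

The singularity is called \emph{conical} in the first case and \emph{logarithmic} in the second one, and $\beta/2$ is its order.

\section{Models at infinity}\label{Sect_Models}

Throughout this section $z\colon X\to\C$ is as above and has no multiple fibers.
We allow infinitely many singular fibers, and the only assumption at infinity is
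\begin{equation}\label{Eq_Lower}
w\ge c\,(1+|z|)^{-2}.
\end{equation}

\subsection{The Weierstrass data}

Let $g_2$ and $g_3$ be the Weierstrass invariants of the lattice $\Z\varpi_1+\Z\varpi_2$, and put $\dd=g_2^3-27g_3^2$ and $j=1728\,g_2^3/\dd$.
These are single-valued functions of $z$.

Since the canonical bundle is trivial, $X$ contains no $(-1)$-curves.
Since no fiber is multiple, local sections exist.
Hence over a small disc $X$ is the minimal resolution of a Weierstrass model $y^2=4x^3-a_2x-a_3$.
The form $dz\wedge dx/y$ has neither zeros nor poles on this resolution, and the discriminant vanishes at each point to the order given by the Euler characteristic of the fiber~\cite{Mir}.
The ratio of $dz\wedge dx/y$ and $\Omega$ is a nowhere vanishing function of $z$.
It follows that $g_2$ and $g_3$ are entire and
\begin{equation}\label{Eq_Ord}
\operatorname{ord}_b\dd=\chi(F_b)\qquad\text{for all }b\in\C .
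\end{equation}

If $\dd(\tau)$ denotes the modular discriminant, then $\dd=\varpi_1^{-12}\dd(\tau)$.
By~\eqref{Eq_SK} we have $w^6|\dd|=(\im\tau)^6|\dd(\tau)|$.
The right hand side is modular invariant, and the $q$-expansions on the standard fundamental domain give
\begin{equation}\label{Eq_Key}
w^6\,|\dd|\asymp\frac{\log^6(2+|j|)}{1+|j|}.
\end{equation}

\begin{lem}\label{Lem_Poly}
There are finitely many singular fibers, $\dd$ is a polynomial of degree $\chi=\chi(X)$, and $j$ is rational.
Let $n\ge0$ be the order of the pole of $j$ at infinity, with $n=0$ if there is no pole.
Then for large $|z|$
\begin{equation}\label{Eq_wAsymp}
w\asymp|z|^{-\chi/6}\quad\text{if } n=0,\qquad
w\asymp|z|^{-(\chi+n)/6}\log|z|\quad\text{if } n>0 .
\end{equation}
Moreover, $\chi+n\le12$, and $g_2$, $g_3$ are polynomials of degrees at most $4$ and $6$ respectively.
\end{lem}

\begin{proof}
The right hand side of~\eqref{Eq_Key} is at most $C(1+|j|)^{-1/2}$.
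Together with~\eqref{Eq_Lower} this yields
\[
|\dd|\,(1+|j|)^{1/2}\le C(1+|z|)^{12}.
\]
Hence $\dd$ is a polynomial.
By~\eqref{Eq_Ord} the singular fibers are finite in number and $\deg\dd=\sum_b\chi(F_b)=\chi(X)$.
The same inequality now shows that $j$ grows at most polynomially, so that $j$ is rational.
Thus~\eqref{Eq_wAsymp} follows from~\eqref{Eq_Key}, and a comparison with~\eqref{Eq_Lower} gives $\chi+n\le12$.
Finally, $g_2^3$ and $g_3^2$ are constant multiples of $j\dd$ and $(j-1728)\dd$, both of which are $O(|z|^{12})$.
\end{proof}

\subsection{The singularity at infinity}

\begin{proposition}\label{Prop_Models}
Under the assumption~\eqref{Eq_Lower}, statements 2 and 3 of Theorem~\ref{Thm_Main} hold.
\end{proposition}

\begin{table}[ht]
\renewcommand\arraystretch{1.35}
\centering
\begin{tabular}{|c|c|c|c|c|}
\hline
\textbf{Singularity} & $\chi(X)$ & $\beta$ & \textbf{Trace of holonomy} & \textbf{Fiber $F$}\\ \hline
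conical & $0$ & $-4$ & $2$ & ($X=\C\times E$)\\ \hline
conical & $2,\ 3,\ 4$ & $-\frac{11}3,\ -\frac72,\ -\frac{10}3$ & $1,\ 0,\ -1$ & $\mathrm{II}^*,\ \mathrm{III}^*,\ \mathrm{IV}^*$\\ \hline
conical & $6$ & $-3$ & $-2$ & $\rI_0^*$\\ \hline
conical & $8,\ 9,\ 10$ & $-\frac83,\ -\frac52,\ -\frac73$ & $-1,\ 0,\ 1$ & $\mathrm{IV},\ \mathrm{III},\ \mathrm{II}$\\ \hline
conical & $12$ & $-2$ & $2$ & $\rI_0$\\ \hline
logarithm & $6-n$ & $-3$ & $-2$ & $\rI_n^*$\\ \hline
logarithm & $12-n$ & $-2$ & $2$ & $\rI_n$\\ \hline
\end{tabular}
\caption{Singularities of the special K\"ahler structure at infinity. The order of the singularity is $\beta/2$, and $n\ge 1$ in the last two rows.}\label{Table}
\end{table}

\begin{proof}
If $j$ is constant, then $\Xi=0$.
In this case $w$ is a constant multiple of $|\dd|^{-1/6}$ and the flat connection is the Levi-Civita connection, so that the conclusion of Theorem~\ref{Thm_CH} is immediate.
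Otherwise we use the identity $dj/d\tau=-2\pi i\,jE_6/E_4$, where $E_4$ and $E_6$ are the Eisenstein series.
It shows that $\Xi$ is a constant multiple of $(j'g_2/jg_3)\,dz^3$.
Hence $\Xi$ has finite order at infinity and Theorem~\ref{Thm_CH} applies.

In the coordinate $\zeta=1/z$ the metric is $w|\zeta|^{-4}|d\zeta|^2$.
By~\eqref{Eq_wAsymp} the singularity is logarithmic precisely if $n>0$, and
\[
\beta=\frac{\chi+n}6-4\in[-4,-2].
\]
The holonomy is integral, so that $2\cos\pi\beta\in\Z$.
In the logarithmic case we even have $\beta\in\Z$.
This leaves exactly the values in the first four columns of Table~\ref{Table}.

Next we show that $X\to\C$ has a section, following Kodaira's argument~\cite[Ch.\,V]{BHPV}.
Define a holomorphic vector field $V$ by
\begin{equation}\label{Eq_V}
\Omega(V,\cdot)=dz .
\end{equation}
It is tangent to the fibers.
The sheaf $\cO$ of the base acts on $X$ by letting $f$ act as the time-one flow of $f(z)V$, and this action is transitive on smooth fibers.
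Its kernel $\mathcal P\subset\cO$ is a constructible sheaf, which is the period lattice away from the critical values.
Choose local sections over a covering by discs, whose overlaps contain no critical values.
Their differences define a class in $H^1(\C,\cO/\mathcal P)$.
This group vanishes, because $H^1(\C,\cO)=0$ and constructible sheaves on an affine curve have no second cohomology.
Hence the local sections can be translated so that they glue.

Thus $X$ is the minimal resolution of $\{y^2=4x^3-g_2x-g_3\}$.
If $g_2$ and $g_3$ are constant, then $X=\C\times E$.
Otherwise, by the degree bounds of Lemma~\ref{Lem_Poly}, this equation is a minimal Weierstrass equation of a rational elliptic surface $Y\to\mathbb P^1$, see~\cite{Mir}.
Then $X=Y\setminus F$, where $F$ is the fiber over infinity.
The Kodaira type of $F$ is read off from $\chi(F)=12-\chi$ and $n$.
\end{proof}

\section{Proofs of the main theorem and its corollaries}\label{Sect_Proofs}

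From now on $X$ is a complete hyperk\"ahler four-manifold with one end, and one of its complex structures is fixed.
We first solve the Poisson equation with a gradient bound.
From the solution we obtain the fibration together with~\eqref{Eq_Lower}, and after that we compute the energy.

\begin{lem}\label{Lem_Grad}
Let $u$ be harmonic near the closure of $B=B(x,R)$.
Assume that there is $\kappa>0$ with $\int_{B\cap\{a<u<b\}}|\nabla u|^2\le\kappa\,(b-a)$ for all $a<b$.
Then
\[
|\nabla u|(x)\le \frac{C\kappa R}{\Vol B(x,R)}
\]
with a universal constant $C$.
\end{lem}

\begin{proof}
We may assume $\nabla u(x)\ne0$.
Let $y\in B$ maximize $(R-d(x,y))^3|\nabla u|(y)$, and put $s=\frac12(R-d(x,y))$ and $M=|\nabla u|(y)$.
On $B(y,s)$ we have $|\nabla u|\le8M$, so that $u$ oscillates there by at most $16Ms$.
By (R3) and the hypothesis, $M^2\Vol B(y,s)\le C\kappa Ms$.
By (R1),
\[
\Vol B(y,s)\ge\Bigl(\frac s{2R}\Bigr)^4\Vol B(y,2R)\ge\Bigl(\frac s{2R}\Bigr)^4\Vol B(x,R).
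\]
Therefore $R^3|\nabla u|(x)\le(2s)^3M\le C\kappa R^4/\Vol B(x,R)$.
\end{proof}

\begin{lem}\label{Lem_Poisson}
For each $f\in C_c^\infty(X)$ there is a solution of $\Delta v=f$ such that
\begin{equation}\label{Eq_GradV}
|\nabla v|\le \frac{Cr}{\Vol(r)}\le C\qquad\text{for large } r .
\end{equation}
If $\int_Xf>0$, then $v$ is bounded below.
\end{lem}

\begin{proof}
Since $X$ has one end, there is a compact smooth domain $K$ with connected complement, whose interior contains $\supp f$.
Exhaust $X$ by connected, relatively compact, smooth domains $U_i\supset K$.
Let $v_i$ solve $\Delta v_i=f$ on $U_i$ with zero boundary values.
Testing the equation with $T(v_i)$, where $T(t)=\int_0^t\mathbf 1_{(a,b)}$, we obtain
\[
\int_{\{a<v_i<b\}}|\nabla v_i|^2\le\|f\|_{L^1}(b-a).
\]
By Lemma~\ref{Lem_Grad} the gradients $\nabla v_i$ are uniformly bounded on compact subsets of $X\setminus\supp f$.
Fix $x_0\in\partial K$.
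The closure of $X\setminus K$ is connected, hence the functions $v_i-v_i(x_0)$ are locally uniformly bounded on it.
By the maximum principle they are uniformly bounded on $K$ as well.
A subsequence converges to a solution $v$.

If $r=r(x)$ is large, then Lemma~\ref{Lem_Grad} applies to $v_i$ on $B(x,r/2)$ for large $i$.
By (R1) we have $\Vol B(x,r/2)\ge c\Vol(r)\ge cr$, which proves~\eqref{Eq_GradV}.

Assume $\int f>0$ and put $m_i=\min_{\partial K}v_i$.
If $m_i>0$, then $v_i\ge0$ on $U_i\setminus K$.
The outward normal derivative of $v_i$ on $\partial U_i$ is then non-positive, which contradicts $\int f>0$.
Hence $m_i\le0$, and the minimum principle gives $v_i\ge m_i$ on $U_i\setminus K$.
Since $m_i-v_i(x_0)$ is bounded, $v$ is bounded below.
\end{proof}

The first assertion of the next lemma is a familiar consequence of the anti-self-duality of $L^2$ harmonic forms. What we need is the case of equality.

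\begin{lem}\label{Lem_Index}
Every divisor $D$ with compact support satisfies $D^2\le0$.
Assume that $D\neq0$ is effective and $D^2=0$.
Then $\cO(D)$ has a flat Hermitian metric, for which the logarithm $G$ of the norm of the canonical section is bounded below near infinity and satisfies
\begin{equation}\label{Eq_G}
dd^cG=[D],\qquad |\nabla G|\le C\quad\text{for large } r .
\end{equation}
\end{lem}

\begin{proof}
Choose a Hermitian metric on $\cO(D)$ such that the canonical meromorphic section $\sigma$ has norm one outside a compact set.
Its Chern form $\gamma$ has compact support, and
\[
dd^c\log|\sigma|=[D]-\gamma,\qquad \int\gamma\wedge\gamma=D^2,\qquad\int\gamma\wedge\omega=\int_D\omega .
\]
By Lemma~\ref{Lem_Poisson} there is a function $v$ satisfying~\eqref{Eq_GradV}, for which $\eta=\gamma-dd^cv$ obeys $\eta\wedge\omega=0$.
Thus $\eta$ is closed and anti-self-dual.

Let $\phi$ be a cutoff function, which equals $1$ on $B_s$, vanishes outside $B_{2s}$, and satisfies $|d\phi|\le2/s$.
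For large $s$ we have $\int\phi^2\eta\wedge\gamma=D^2$, and therefore
\begin{align*}
\int\phi^2|\eta|^2=-\int\phi^2\,\eta\wedge\eta
&=-D^2-\int d(\phi^2)\wedge d^cv\wedge\eta\\
&\le-D^2+\frac12\int\phi^2|\eta|^2+C\int|d\phi|^2|\nabla v|^2 .
\end{align*}
By~\eqref{Eq_GradV} and (R1) the last integral is at most $C/\Vol(s)$, which tends to zero.
Hence $\frac12\int|\eta|^2\le-D^2$.

This proves $D^2\le0$.
If $D^2=0$, then $\eta=0$.
In this case the metric $e^v|\cdot|$ is flat, and $G=\log|\sigma|+v$ satisfies~\eqref{Eq_G}.
If in addition $D\neq0$ is effective, then $\int_D\omega>0$, so that $v$ is bounded below.
\end{proof}

\begin{lem}\label{Lem_Proper}
The function $G$ of Lemma~\ref{Lem_Index} tends to $+\infty$ at infinity.
\end{lem}

\begin{proof}
On the universal covering of $X$ the flat bundle $\cO(D)$ is trivial, so that $e^G$ is the absolute value of a non-constant holomorphic function.
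By (R2), $G$ is not bounded above.
After adding a constant we may assume that $G>0$ near infinity.

Let $E_s$ be the unbounded component of $X\setminus\overline B_s$.
The set $K_s=X\setminus E_s$ is compact and connected.
We claim that $S_s=\partial E_s$ is connected.
Otherwise write $S_s=S'\sqcup S''$ with $S'$ and $S''$ compact and non-empty.
Take copies $K^{(k)}$ of $K_s$ and $E^{(k)}$ of $\overline E_s$ for $k\in\Z$.
Glue $K^{(k)}$ to $E^{(k)}$ along $S'$, and $E^{(k)}$ to $K^{(k+1)}$ along $S''$.
The result is a connected covering of $X$ with infinitely many ends, which contradicts (R4).

By (R1), $S_s\subset\partial B_s$ is covered by a bounded number of balls of radius $s/4$ centered on $S_s$.
For large $s$ the function $G$ is positive and harmonic on the concentric balls of radius $s/2$.
Since $S_s$ is connected, (R2) yields
\[
\min_{S_s}G\ge c\max_{S_s}G=c\max_{K_s}G,
\]
where the equality holds because $G$ is subharmonic.
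The right hand side tends to $+\infty$ as $s\to\infty$.
Finally, a point $x\in E_s$ lies in $K_t$ for all large $t$, and the minimum principle on $E_s\cap K_t$ gives $G(x)\ge\min\bigl(\min_{S_s}G,\min_{S_t}G\bigr)$.
Letting $t\to\infty$, we obtain $G\ge\min_{S_s}G$ on $E_s$.
\end{proof}

\begin{proposition}\label{Prop_Fibration}
Under the hypotheses of Theorem~\ref{Thm_Main}, statement 1 of that theorem holds.
Moreover, $z$ has no multiple fibers and
\begin{equation}\label{Eq_dz}
|dz|\le C(1+|z|)\qquad\text{on } X .
\end{equation}
\end{proposition}

\begin{proof}
Call a non-zero effective divisor $D$ \emph{isotropic} if its support is compact and connected, its multiplicities have no common factor, and $D^2=0$.
By Lemma~\ref{Lem_Index} the intersection form on compact divisors is negative semi-definite.
Hence an isotropic divisor $D$ has intersection number zero with every compact curve.
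Consequently, a compact irreducible curve meeting $\supp D$ is contained in it.
By Zariski's lemma $D$ is determined by its support, so that distinct isotropic divisors are disjoint.

By assumption $Z$ supports a non-zero divisor of square zero.
Write it as $D_+-D_-$, where $D_\pm$ are effective and have no common component.
The three terms in $D_+^2+D_-^2-2D_+\cdot D_-$ are non-positive, hence they vanish.
Passing to a connected component of $D_+$ or $D_-$ and dividing by the common factor, we find an isotropic divisor $D_0$.
Its support is all of $Z$, because $Z$ is connected.

\medskip\noindent
\textbf{Step 1: The local fibration.}
Let $D$ be isotropic and let $G$ be the associated function.
The canonical bundle is trivial, so that $D$ belongs to Kodaira's list, whose derivation uses only intersection numbers and adjunction~\cite[Sect.\,V.7]{BHPV}.
We claim that the flat bundle $\cO(D)$ has trivial holonomy along $\supp D$.
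If $D$ is not of type $\rI_k$, $k\ge0$, then $\supp D$ is simply connected.
If $D$ is of type $\rI_k$, then $D$ is reduced and has trivial dualizing sheaf.
By adjunction $\cO(D)|_D$ has a nowhere vanishing holomorphic section.
Its norm is constant by the maximum principle, hence it is parallel.

Thus on a neighborhood of $\supp D$ the canonical section is a holomorphic function $\zeta$ with divisor $D$ and $|\zeta|=e^G$.
By Lemma~\ref{Lem_Proper}, for $t\ll0$ the set $\{G<t\}$ lies in this neighborhood and $\zeta$ maps it properly onto a disc.
Since $D$ is connected and its multiplicities have no common factor, the Stein factorization shows that the nearby fibers are connected.
After decreasing $t$ they are also smooth, so that they are isotropic divisors.

\medskip\noindent
\textbf{Step 2: The global fibration.}
By Step 1 the union of all isotropic divisors is open.
Let $X_0$ be its connected component containing $D_0$.
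The area of these divisors is locally constant, hence all those in $X_0$ have the same area $A$.

Let $G_0$ be the function associated with $D_0$.
It is plurisubharmonic and therefore constant on each compact connected curve.
Assume that $x_i\in X_0$ converge to $x\in X$, and let $D_i$ be the isotropic divisor through $x_i$.
By Lemma~\ref{Lem_Proper} all $D_i$ lie in one compact sublevel set of $G_0$.
By Bishop's theorem~\cite{Bishop} a subsequence converges to a compact effective divisor with connected support containing $x$.
This limit has square zero, so that it is a multiple of an isotropic divisor.
Hence $X_0$ is closed, and $X_0=X$.

The functions $\zeta$ of Step 1 are charts, which turn the set $\Sigma$ of isotropic divisors into a Riemann surface.
The projection $X\to\Sigma$ is proper and holomorphic, and its fibers are connected and not multiple.
Smooth fibers are elliptic by adjunction.
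The universal covering of $\Sigma$ is not the disc, for otherwise the universal covering of $X$ would carry a non-constant bounded holomorphic function, contrary to (R2).
Since $\Sigma$ has exactly one end, $\Sigma\cong\C$.
Choose the coordinate $z$ on $\Sigma$ so that $D_0=\{z=0\}$.

\medskip\noindent
\textbf{Step 3: The gradient bound.}
The function $G_0-\log|z|$ is pluriharmonic on $X$, and hence descends to a harmonic function on $\C$.
The latter is bounded below by $-\log|z|-C$ near infinity and is therefore constant.
Now~\eqref{Eq_G} gives $|dz|\le C|z|$ outside a compact set.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{Thm_Main}}]
Statement 1 is contained in Proposition~\ref{Prop_Fibration}.
Let $V$ be the vector field~\eqref{Eq_V}.
We use Hermitian norms, so that $|V|=|dz|$.
On a smooth fiber we have $\vartheta(V)=\pm1$, and hence~\eqref{Eq_SK} and~\eqref{Eq_dz} imply
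\[
w=c\int_{F_z}|V|^{-2}\,\omega\ge cA\,(1+|z|)^{-2}.
\]
This is~\eqref{Eq_Lower}, and statements 2 and 3 follow from Proposition~\ref{Prop_Models}.
By Lemma~\ref{Lem_Poly} we have $\chi(X)\le12$, and there is $R_0\geq 1$ such that all critical values lie in $\{|z|<R_0\}$.
It remains to compute the energy.

\medskip\noindent
\textbf{Step 1: An integral bound for $\nabla V$.}
Since $V$ is holomorphic and $g$ is Ricci-flat, the Bochner formula reads $\Delta|V|^2=2|\nabla V|^2$.
For a function $\psi$ of $z$ we have $\Delta\psi=c\,\psi_{z\bar z}|dz|^2$.
Moreover, $|dz|^2d\mathrm{vol}$ is a constant multiple of $i\,dz\wedge d\bar z\wedge\omega$, so that $\int_{\{|z|\le R\}}|dz|^2=cAR^2$.
Let $R\ge1$.
Choose $\psi\geq0$ equal to $1$ for $|z|\le R$, vanishing for $|z|\ge2R$, and such that $|\psi_{z\bar z}|\le CR^{-2}$.
Using~\eqref{Eq_dz} we obtain
\begin{equation}\label{Eq_NablaV}
\int_{\{|z|\le R\}}|\nabla V|^2\le\frac12\int|V|^2\Delta\psi
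\le CR^{-2}\int_{\{|z|\le2R\}}|dz|^4\le CR^2 .
\end{equation}

\medskip\noindent
\textbf{Step 2: The Chern--Simons form.}
On $\{|z|\ge R_0\}$ the field $V$ has no zeros.
Put $h=\log|V|^2$ and complete $e_1=V/|V|$ to a special unitary frame $(e_1,e_2)$ of $T^{1,0}X$.
In this frame the Levi-Civita connection is represented by
\[
\mathcal A=\begin{pmatrix}a&-\bar b\\ b&-a\end{pmatrix},
\qquad \nabla e_1=a\,e_1+b\,e_2,\qquad \bar a=-a .
\]
Since $V$ is holomorphic, $\nabla V$ is of type $(1,0)$.
Hence $b$ is a $(1,0)$-form and
\begin{equation}\label{Eq_ab}
a=\tfrac12(\partial h-\dbar h),\qquad \nabla V=|V|\,(\partial h\;e_1+b\;e_2).
\end{equation}
The lower left entry of the curvature $\mathcal F$ is $db-2a\wedge b$.
It is of type $(1,1)$, which means that $\partial b=\partial h\wedge b$.
Using this relation and its conjugate, we find
\begin{align*}
\bar b\wedge db+b\wedge d\bar b&=\bar b\wedge\dbar b+b\wedge\partial\bar b+2a\wedge b\wedge\bar b,\\
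(\partial-\dbar)(b\wedge\bar b)&=-\bar b\wedge\dbar b-b\wedge\partial\bar b+2a\wedge b\wedge\bar b .
\end{align*}
Also $da=-\partial\dbar h$, so that $2a\wedge da=-(\partial-\dbar)(h\,\partial\dbar h)$.
Therefore the Chern--Simons form equals
\begin{equation}\label{Eq_CS}
\begin{aligned}
\mathrm{CS}&=\tr\bigl(\mathcal A\wedge d\mathcal A+\tfrac23\mathcal A\wedge\mathcal A\wedge\mathcal A\bigr)\\
&=2a\wedge da-\bar b\wedge db-b\wedge d\bar b+4a\wedge b\wedge\bar b\\
&=(\partial-\dbar)\bigl(b\wedge\bar b-h\,\partial\dbar h\bigr).
\end{aligned}
\end{equation}

\medskip\noindent
\textbf{Step 3: The Chern--Gauss--Bonnet formula.}
The Euler form is $c_2=\frac1{8\pi^2}\tr(\mathcal F\wedge\mathcal F)$.
Choose a second $\mathrm{SU}(2)$-connection on $T^{1,0}X$, for which the frame $(e_1,e_2)$ is parallel on $\{|z|\ge R_0\}$.
Its Euler form has compact support, and the integral of this form is the Euler number of $\{|z|\le R_0\}$ relative to $V$.
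Since $V$ is tangent to the boundary and does not vanish there, this number is $\chi(X)$ by the Poincar\'e--Hopf theorem.
The two Euler forms differ by the differential of a globally defined three-form, which equals $\frac1{8\pi^2}\mathrm{CS}$ on $\{|z|\ge R_0\}$.

Let $\phi$ be a compactly supported function of $z$, which equals $1$ near $\{|z|\le R_0\}$.
By~\eqref{Eq_CS} and Stokes' theorem,
\begin{align*}
\int\phi\,|\Rm|^2-8\pi^2\chi(X)=-\int d\phi\wedge\mathrm{CS}
&=-2\int\partial\dbar\phi\wedge\bigl(b\wedge\bar b-h\,\partial\dbar h\bigr)\\
&=-2\int\partial\dbar\phi\wedge\bigl(b\wedge\bar b+\partial h\wedge\dbar h\bigr).
\end{align*}
Here $\partial\dbar\phi=\phi_{z\bar z}\,dz\wedge d\bar z$.
By~\eqref{Eq_ab}, the product $|dz|^2(|b|^2+|\partial h|^2)$ is a constant multiple of $|\nabla V|^2$.
Hence
\begin{equation}\label{Eq_Final}
\Bigl|\int\phi\,|\Rm|^2-8\pi^2\chi(X)\Bigr|\le C\int|\phi_{z\bar z}|\,|\nabla V|^2 .
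\end{equation}

Fix a smooth non-increasing function $\lambda$, which equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$.
For large $L$ take $\phi=\lambda(L^{-1}\log|z|)$.
Then $|\phi_{z\bar z}|\le CL^{-2}|z|^{-2}$, and $\phi_{z\bar z}$ is supported in the union of at most $CL$ annuli of the form $\{R/2\le|z|\le R\}$.
By~\eqref{Eq_NablaV} each of them contributes at most $CL^{-2}$ to the right hand side of~\eqref{Eq_Final}.
Letting $L\to\infty$ and using monotone convergence, we obtain statement 4.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{Cor_Classification}}]
If $X$ is not flat, then it is a gravitational instanton by Theorem~\ref{Thm_Main}, and~\cite[Thm.\,1.2]{SZ} applies.
The cross-section of the end of $X$ is a two-torus bundle over a circle, so that its fundamental group contains $\Z^2$.
This excludes ALE and ALF ends, whose fundamental groups are virtually cyclic.

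Let $g$ be a complete Ricci-flat K\"ahler metric on $X=Y\setminus F$ or on $X=\C\times E$.
The canonical bundle is flat, and it is holomorphically trivial on a smooth fiber.
As in Step 1 of the proof of Proposition~\ref{Prop_Fibration}, its holonomy along this fiber is trivial.
Since $X\to\C$ has a section and a simply connected base, $\pi_1(X)$ is generated by loops in the fiber.
Hence $g$ is hyperk\"ahler and Theorem~\ref{Thm_Main} applies.
The energy is $8\pi^2\chi(X)$, which is positive for $Y\setminus F$ and vanishes for $\C\times E$.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{Cor_SLag}}]
A special Lagrangian immersion is holomorphic for one of the complex structures on $X$.
It factors through an unramified covering of the normalization of its image, so that the image is an irreducible curve of positive geometric genus.
By Theorem~\ref{Thm_Main} this curve is a fiber, which is smooth because its arithmetic genus is one.
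All smooth fibers are special Lagrangian for the original complex structure.

If the energy is infinite, then by Theorem~\ref{Thm_Main} every compact connected curve has a negative definite intersection matrix.
By adjunction its components are smooth rational curves of square $-2$.
Connected negative definite configurations of such curves are of type ADE.
\end{proof}

\begin{remark}
Theorem~\ref{Thm_Main} does not decide whether every complete hyperk\"ahler four-manifold of finite topological type has finite energy.
It shows that in a counterexample all compact holomorphic curves, for all complex structures, would be ADE configurations.
A natural next step is to replace the curve $Z$ by a non-zero class of square zero in $H_2(X;\mathbb Q)$.
Our argument uses the holomorphic representative to produce the first fiber, and we do not know how to dispense with it.
\end{remark}

\end{document}
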